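\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\rd}{\operatorname{rd}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Alt}{\operatorname{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Wild ramification and Hilbert's 13th Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

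\begin{abstract}
Suppose the general complex polynomial of degree $n$ is solved by a formula in which algebraic functions of $d$ variables are nested at most $r$ deep. We show that $d > n/3^r - m$, even if radicals and roots of polynomials of degree $<m$ are allowed without limit and are not counted in the depth. For unrestricted depth we prove a dichotomy in characteristic $p>0$: either every algebraic group has resolvent degree $\leqslant d$, or functions of $d$ variables cannot reduce the general polynomial of degree $n$ to fewer than $n/p - O(1)$ parameters. For the group $\SL_n(\bbF_q)$ in its own characteristic we find the least possible total number of variables in a formula. We do not decide whether resolvent degree can exceed $1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$, and let
\[ f_n(x) = x^n + a_1 x^{n-1} + \ldots + a_n \]
be the polynomial whose coefficients are independent variables over $k$. Hilbert's 13th Problem, in its algebraic form, concerns the least $d$ for which a root of $f_n$ can be built from $a_1, \ldots, a_n$ using arithmetic operations and algebraic functions of $d$ variables. This number is the resolvent degree $\rd_k(\Sym_n)$. It was defined by Brauer~\cite{brauer} and Arnold--Shimura~\cite{as}. Farb and Wolfson~\cite{fw} extended the definition to finite groups, and Reichstein~\cite{rei} to algebraic groups.

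Over the complex numbers, Reichstein and Scavia~\cite{rs} have recently proved that $\rd_k(\Sym_n) \leqslant n-2-\lfloor\sqrt{n-2}\rfloor$ for $n \geqslant 5$. Further upper bounds in small characteristic are due to Edens and Reichstein~\cite{er}. No group is known to have resolvent degree $>1$, and lower bounds are available only for restricted kinds of formulas. Buhler and Reichstein~\cite{br} showed that in characteristic $0$ a formula using a single algebraic function needs $\lfloor n/2 \rfloor$ variables. Burda~\cite{burda} gave lower bounds on the total number of functions in a formula, radicals included. Such arguments rest on abelian subgroups of $\Sym_n$, and the obstructions they produce disappear once enough radicals have been adjoined.

In this paper we construct an obstruction which radicals do not remove. Let $m \geqslant 5$, and let $K$ be a field containing $k$. Denote by $K^{[m]}$ the compositum of all finite normal extensions of $K$ whose Galois groups have no non-abelian composition factor of order $\geqslant |\Alt_m|$. This field is closed under radicals, and every polynomial of degree $<m$ splits over it. A \emph{layer} of functions of $d$ variables is the passage from $K$ to the field $K^{+d}$ generated by the algebraic closures of all subfields $k \subset F \subset K$ with $\trdeg_k(F) \leqslant d$. Define recursively
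\[ K^{[m; \, d_1, \ldots, d_r]} = \Big( \big(K^{[m; \, d_1, \ldots, d_{r-1}]}\big)^{+d_r} \Big)^{[m]} . \]
An element of this field is given by a formula of arbitrary length. Only the nesting of the steps outside the operation $K \mapsto K^{[m]}$ is limited. These steps may have any degree and any monodromy, and each layer may contain any number of them.

\begin{thm} \label{thm.main1}
Put $p = \Char(k)$ if $\Char(k) > 0$, and $p = 2$ if $\Char(k) = 0$. If $f_n$ has a root in $k(a_1, \ldots, a_n)^{[m; \, d_1, \ldots, d_r]}$ and $d_1, \ldots, d_r \leqslant d$, then
\[ n < (p+1)^r (m+d) - d . \]
In particular, in characteristic $0$ we have $d > n/3^r - m$.
\end{thm}

Thus for fixed $r$ the number of variables must grow linearly with $n$, even if all equations of degree $o(n)$ may be solved at no cost.

Our second result places no limit on the depth. Let $K^{(d)}$ be the level $d$ closure of $K$; see \cite[Definition 6.1]{rei}. Write $\ed_k^{(d)}(n)$ for the essential dimension of the splitting field of $f_n$ over $k(a_1, \ldots, a_n)^{(d)}$. This is the number of parameters left in $f_n$ after arbitrary use of functions of $d$ variables.

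\begin{thm} \label{thm.main2}
Assume $\Char(k) = p > 0$, and let $d \geqslant 1$. Then one of the following holds.

\smallskip
(a) $\rd_k(G) \leqslant d$ for every algebraic group $G$ over $k$.

\smallskip
(b) $\rd_k(\Sym_\mu) > d$ for some $\mu$. For every such $\mu$ and every $n$,
\[ \ed_k^{(d)}(n) > \frac{n - (p+1)\mu}{p} , \]
and the same inequality holds over every algebraically closed field of characteristic $0$.
\end{thm}

For example, suppose functions of one variable could reduce the general complex polynomial to $o(n)$ parameters. Then in every positive characteristic all algebraic groups would have resolvent degree $\leqslant 1$.

For special linear groups the method gives an exact answer.

\begin{thm} \label{thm.main3}
Assume $\Char(k) = p > 0$, let $q \geqslant 4$ be a power of $p$, and let $n \geqslant 2$. Set $L = k(x_1, \ldots, x_n)$ and $K = L^{\SL_n(\bbF_q)}$. Then the least value of $d_1 + \ldots + d_r$ such that $L \subset K^{[5; \, d_1, \ldots, d_r]}$, where $r$ is arbitrary, equals $n-1$.
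\end{thm}

These theorems fall short of a solution of Hilbert's problem. They do not show that $\rd_k(G) > 1$ for some $G$, and they do not settle \cite[Conjecture 1.4]{rei} on connected groups. Section~\ref{sect.limits} explains where the method stops.

The proofs use two ideas. First, a decomposition group can act non-trivially on wild inertia. If a perfect group $H$ survives an accessory extension on the residue field, then so does the commutator of $H$ with the inertia group. Second, one copy of $H$ can protect about $n/p$ different inertia elements, each on a different face of a cube of valuations. A covering argument then converts the dimension of this cube into a lower bound on the number of parameters.

Several ingredients have precedents. P\'al~\cite{pal} used non-solvable Galois groups of residue fields to construct curves without solvable points. Reduction modulo $p$ is used to bound essential dimension in \cite{brv, fkw}. Lemma~\ref{lem.layer-special} is a variant of \cite[Proposition 5.1]{rei}. The topology on valuations and the anticontinuity of the center map come from Berkovich~\cite{berkovich}, and Lemma~\ref{lem.lebesgue} is Lebesgue's covering theorem combined with a transfer.

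The paper is organized as follows. Section~\ref{sect.prel} recalls facts about valuations. Section~\ref{sect.closure} introduces closure operators, and Section~\ref{sect.ram} studies the ramification which survives them. Section~\ref{sect.cover} contains two topological lemmas. Our main estimate, Proposition~\ref{prop.main}, is proved in Section~\ref{sect.cube}. Theorems~\ref{thm.main1}--\ref{thm.main3} are proved in Sections~\ref{sect.proof12} and~\ref{sect.proof3}.

\section{Preliminaries on valuations} \label{sect.prel}

Valuations may have any rank. The residue field of a valued field $(K, w)$ is denoted by $Kw$, and an algebraic closure of $K$ by $\ol{K}$. We will use the following standard facts; see \cite[Chapters 3 and 5]{ep}.

\smallskip
(V1) If $w$ is a valuation on $\ol{K}$, then $\ol{K}w$ is an algebraic closure of $Kw$. If $K$ is perfect, so is $Kw$.

\smallskip
(V2) If $k \subset F$ has finite transcendence degree, then $\trdeg_{kw}(Fw) \leqslant \trdeg_k(F)$. The inequality is strict if $w$ is trivial on $k$ but not on $F$.

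\smallskip
(V3) Let $L/K$ be normal. Then $\Aut(L/K)$ acts transitively on the extensions to $L$ of a valuation of $K$. The stabilizer of an extension $w$ is its decomposition group. It maps onto $\Aut(Lw/Kw)$. The kernel of this map, the inertia group, is prosolvable. Decomposition and inertia groups map onto the corresponding groups of any normal subextension.

\section{Closure operators} \label{sect.closure}

\begin{defn} \label{def.closure}
A \emph{closure operator} $\cC$ assigns to every algebraically closed field $k$ and every field $K \supset k$ an intermediate field $K \subset \cC_k(K) \subset \ol{K}$, subject to three conditions.

\smallskip
(C1) $\cC_k(K)$ is perfect and has no non-trivial solvable extension.

\smallskip
(C2) A $k$-embedding $\ol{K} \to \ol{K'}$ which takes $K$ into $K'$ takes $\cC_k(K)$ into $\cC_k(K')$. In particular, $\cC_k(K)$ is normal over $K$.

\smallskip
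(C3) $\cC_k(K)w \subset \cC_{kw}(Kw)$ for every valuation $w$ on $\ol{K}$.

\smallskip \noindent
We will usually omit the subscript. We do not require that $\cC(\cC(K)) = \cC(K)$.
\end{defn}

Let $\cS_m$ be the class of finite groups whose non-abelian composition factors have order $< |\Alt_m|$. It is closed under subgroups, quotients and extensions, and $\cS_5$ is the class of solvable groups. Every profinite group $\Gamma$ has a smallest closed normal subgroup $P(\Gamma)$ with pro-$\cS_m$ quotient. Since $\cS_m$ is closed under extensions, $P(P(\Gamma)) = P(\Gamma)$. The field $K^{[m]}$ is the fixed field of $P(\Aut(\ol{K}/K))$ in $\ol{K}$.

\begin{lem} \label{lem.layer-special}
Fix $d \geqslant 0$ and $m \geqslant 5$. For a perfect field $\Omega \supset k$ put $\Omega' = (\Omega^{+d})^{[m]}$. Then $\Omega' w \subset (\Omega w)'$ for every valuation $w$ on $\ol{\Omega}$. Here the right side is formed over $kw$.
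\end{lem}

\begin{proof}
Let $N = \Gal(\ol{\Omega}w / (\Omega w)')$, so that $P(N) = N$. Let $\widetilde{N}$ be the preimage of $N$ in the decomposition group of $w$ over $\Omega$. By (V3), $\widetilde{N}$ maps onto $N$. Hence so does $P(\widetilde{N})$.

Let $k \subset F \subset \Omega$ with $\trdeg_k(F) \leqslant d$. By (V1) and (V2), $\ol{F}w \subset (\Omega w)'$. Thus $\widetilde{N}$ acts on $\ol{F}$ through the inertia group of $\ol{F}/F$. This group is prosolvable, so $P(\widetilde{N})$ acts trivially on $\ol{F}$. As $F$ was arbitrary, $P(\widetilde{N})$ fixes $\Omega^{+d}$. Having no non-trivial pro-$\cS_m$ quotient, it also fixes $\Omega'$. Therefore $N$ fixes $\Omega' w$, and the lemma follows.
\end{proof}

\begin{prop} \label{prop.examples}
(a) $K \mapsto K^{[m; \, d_1, \ldots, d_r]}$ is a closure operator for every $r \geqslant 0$.

\smallskip
(b) $K \mapsto K^{(d)}$ is a closure operator for every $d \geqslant 1$.
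\end{prop}

\begin{proof}
(a) Conditions (C1) and (C2) are clear from the construction. To prove (C3) for $r = 0$, apply Lemma~\ref{lem.layer-special} with $d = 0$ to the perfect closure of $K$. The same lemma gives the induction step.

(b) Let $U$ be the increasing union of the fields $K^{[5; \, d, \ldots, d]}$. Conditions (C1)--(C3) pass to increasing unions, so it is enough to show that $U = K^{(d)}$. The field $K^{(d)}$ is perfect and solvably closed, and it contains the algebraic closure of each of its subfields of transcendence degree $\leqslant d$ over $k$; see \cite[Lemma 3.3, Proposition 6.3 and Corollary 6.5]{rei}. Hence $U \subset K^{(d)}$. Conversely, $U^{+d} = U$. So $U$ contains every tower over $K$ whose steps have essential dimension $\leqslant d$, that is, $K^{(d)} \subset U$.
\end{proof}

Recall that a finite group $G$ is quasi-simple if it is perfect and $G/Z(G)$ is simple. Every proper normal subgroup of such a group is central.

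\begin{defn} \label{def.e}
Let $\cC$ be a closure operator, $K$ a field of finite transcendence degree over $k$, and $L/K$ a Galois extension with quasi-simple group $G$. We denote by $e^{\cC}(L/K)$ the least value of $\trdeg_k(F)$, where $k \subset F \subset \cC(K)$ and
\[ L^{Z(G)} \subset \cC(K) \, \ol{F} . \]
For $n \geqslant 5$ we put $L_n = k(x_1, \ldots, x_n)$, $K_n = L_n^{\Alt_n}$ and $e_k^{\cC}(n) = e^{\cC}(L_n/K_n)$.
\end{defn}

We regard $x_1, \ldots, x_n$ as the roots of $f_n$, so that $K_n$ is a quadratic extension of $k(a_1, \ldots, a_n)$. By (C2), the group $\Gal(L \, \cC(K)/\cC(K))$ is normal in $G$. Consequently
\begin{equation} \label{e.positive}
e^{\cC}(L/K) > 0 \quad \Longleftrightarrow \quad \Gal(L \, \cC(K)/\cC(K)) = G .
\end{equation}

\begin{lem} \label{lem.next}
Let $\cC(K) = K^{[m; \, d_1, \ldots, d_{r-1}]}$ and $\cC'(K) = K^{[m; \, d_1, \ldots, d_r]}$. If $e^{\cC}(L/K) > d_r$ and $G \notin \cS_m$, then $e^{\cC'}(L/K) > 0$.
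\end{lem}

\begin{proof}
Put $\Omega = \cC(K)$. For $k \subset F \subset \Omega$ with $\trdeg_k(F) \leqslant d_r$, the group $N_F = \Gal(\ol{K}/\Omega \ol{F})$ is normal in $\Gal(\ol{K}/\Omega)$. Its image in $G$ is normal and, by assumption, not central. So this image is $G$. If two normal subgroups map onto the perfect group $G$, then so does their commutator, and hence their intersection. By compactness, $\bigcap_F N_F = \Gal(\ol{K}/\Omega^{+d_r})$ maps onto $G$. Since $P(G) = G$, the group $\Gal(\ol{K}/\cC'(K))$ maps onto $G$ as well.
\end{proof}

\begin{lem} \label{lem.noname}
Let $H = \Alt_\mu$, $\mu \geqslant 5$, act on $L = k(z_1, \ldots, z_t)$ by permuting the variables, with the natural action on $z_1, \ldots, z_\mu$. If $e_k^{\cC}(\mu) > 0$, then $e^{\cC}(L/L^H) > 0$.
\end{lem}

\begin{proof}
Identify $k(z_1, \ldots, z_\mu)$ with $L_\mu$. By Galois descent, the $L_\mu$-span of $z_{\mu+1}, \ldots, z_t$ has a basis fixed by $H$. So $M = L^H$ is purely transcendental over $K_\mu$. Choose a valuation $w$ on $\ol{M}$ which is trivial on $K_\mu$ and has $Mw = K_\mu$. If $L \subset \cC(M)$, then (C3) gives $L_\mu \subset \cC(K_\mu)$, a contradiction.
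\end{proof}

\section{Ramification over the closure} \label{sect.ram}

In this section $\cC$ is a closure operator, $L/K$ and $G$ are as in Definition~\ref{def.e}, $\Omega = \cC(K)$, and $w$ is a valuation on $\ol{K}$. We write $D$ and $I$ for the decomposition and inertia groups of $w$ in $L/K$. We write $D'$ and $I'$ for those in $L\Omega/\Omega$. All four are subgroups of $G$.

\begin{prop} \label{prop.ram}
The group $D'$ is normal in $D$. Let $H \subset D$ be a quasi-simple subgroup which acts faithfully on $Lw$, and put $M = (Lw)^H$. Assume that $e^{\cC}(Lw/M) > 0$, where the base field is $kw$. Then

\smallskip
(a) $H \subset D'$ and $[H, I] \subset I'$.

\smallskip
(b) $e^{\cC}(L/K) \geqslant e^{\cC}(Lw/M)$.

\smallskip
(c) The inequality in (b) is strict if $w$ is trivial on $k$ and $[H, I] \not\subset Z(G)$.
\end{prop}

\begin{proof}
Let $\mathbf{D}$ and $\mathbf{I}$ be the decomposition and inertia groups of $w$ in $\Aut(\ol{K}/K)$. Let $\mathbf{D}'$ and $\mathbf{I}'$ be their intersections with the normal subgroup $\Gal(\ol{K}/\Omega)$. By (V3), these four groups map onto $D$, $I$, $D'$ and $I'$. Both $\mathbf{D}'$ and $\mathbf{I}$ are normal in $\mathbf{D}$, so $[\mathbf{D}', \mathbf{I}] \subset \mathbf{D}' \cap \mathbf{I} = \mathbf{I}'$. Thus $D'$ is normal in $D$, and
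\begin{equation} \label{e.comm} [D', I] \subset I' . \end{equation}

(a) By (C3) and (C2), $\Omega w \subset \cC(Kw) \subset \cC(M)$. By~\eqref{e.positive}, the action of any $h \in H$ on $Lw$ extends to an automorphism of $\ol{K}w$ over $\cC(M)$, and so over $\Omega w$. By (V3) this automorphism lifts to $\mathbf{D}'$. Hence $H \subset D'I$. The group $D'I/D'$ is solvable and $H$ is perfect, so $H \subset D'$. Now use~\eqref{e.comm}.

\smallskip
(b) Choose $F \subset \Omega$ with $L^{Z(G)} \subset \Omega\ol{F}$ and $\trdeg_k(F) = e^{\cC}(L/K)$. Let
\[ N = \Gal\big(\ol{K}w \, / \, \cC(M) \cdot \ol{F}w\big), \]
and let $\widetilde{N}$ be its preimage in $\mathbf{D}'$. The group $\widetilde{N}$ fixes $\Omega$ and acts on $\ol{F}$ through an inertia group. So its image in $G/Z(G)$ is solvable, and then so is its image in $G$. It follows that the image of $N$ in $H$ is solvable.

This image is also normal in $H$. Indeed, $Fw \subset \cC(M)$, so $N$ is normal in $\Gal(\ol{K}w/\cC(M))$, and the latter group maps onto $H$. Thus $N$ maps into $Z(H)$. In other words, $(Lw)^{Z(H)} \subset \cC(M) \cdot \ol{F}w$. By (V1) and (V2),
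\begin{equation} \label{e.trdeg} e^{\cC}(Lw/M) \leqslant \trdeg_{kw}(Fw) \leqslant \trdeg_k(F). \end{equation}

(c) If $w$ were trivial on $F$, it would be trivial on $\ol{F}$. Then $\mathbf{I}'$ would fix $\Omega\ol{F}$, and $I'$ would lie in $Z(G)$. This contradicts (a). Hence the second inequality in~\eqref{e.trdeg} is strict by (V2).
\end{proof}

\begin{cor} \label{cor.char0}
For any valuation $w$ on $k$ and any $n \geqslant 5$, $e_k^{\cC}(n) \geqslant e_{kw}^{\cC}(n)$.
\end{cor}

\begin{proof}
We may assume that the right side is positive. Extend $w$ to the Gauss valuation on $k(x_1, \ldots, x_n)$, and then to the algebraic closure. The Gauss valuation is $\Alt_n$-invariant, with residue field $kw(x_1, \ldots, x_n)$. Apply Proposition~\ref{prop.ram}(b) with $H = G = \Alt_n$.
\end{proof}

\section{Two covering lemmas} \label{sect.cover}

Let $Q = [0,1]^s$, where $s \geqslant 1$. Let $X$ be a compact Hausdorff space and $\rho = (\rho_1, \ldots, \rho_s) \colon X \to Q$ a continuous map. We call a subset of $X$ \emph{small} if there is no $j$ for which it meets both $\rho_j^{-1}(0)$ and $\rho_j^{-1}(1)$. The \emph{order} of a finite cover is the largest number of its members with a common point.

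\begin{lem} \label{lem.lebesgue}
Suppose $\rho$ identifies $Q$ with the quotient of $X$ by an action of a finite group $\Delta$. Then every finite cover of $X$ by small open sets has order $\geqslant s+1$.
\end{lem}

\begin{proof}
Suppose some such cover has order $\leqslant s$, and let $(\varphi_U)$ be a subordinate partition of unity. Since each member $U$ is small, we can choose a vertex $\epsilon(U)$ of $Q$ whose $j$th coordinate is $0$ if $U$ meets $\rho_j^{-1}(0)$, and $1$ if $U$ meets $\rho_j^{-1}(1)$. Define
\[ \psi = \sum_U \varphi_U \, \epsilon(U) \colon X \to Q . \]
Then $\psi_j(x) = \rho_j(x)$ whenever $\rho_j(x) \in \{0, 1\}$. Put $A = \rho^{-1}(\partial Q)$. The linear homotopy between $\psi$ and $\rho$ is a homotopy of maps of pairs $(X, A) \to (Q, \partial Q)$.

The image of $\psi$ lies in a finite union of convex hulls of at most $s$ points. It therefore misses an interior point of $Q$. Hence $\rho^* = \psi^*$ vanishes on the \v{C}ech cohomology group $H^s(Q, \partial Q; \bbQ) \simeq \bbQ$. But $\rho^*$ is an isomorphism of this group onto $H^s(X, A; \bbQ)^{\Delta}$; see \cite[Theorem III.7.2]{bredon}. This is a contradiction.
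\end{proof}

\begin{lem} \label{lem.center}
Let $Z$ be a $k$-variety of dimension $\leqslant e$, viewed as a scheme. Let $z \colon X \to Z$ be a map under which closed subsets have open preimages. If the fibers of $z$ are small, then $X$ has a finite cover of order $\leqslant e+1$ by small open sets.
\end{lem}

\begin{proof}
For $x \in X$ let $Y_x$ be the closure of the point $z(x)$. Then $z^{-1}(Y_x)$ is an open neighborhood of $x$. For $x'$ in this neighborhood, $\dim Y_{x'} \leqslant \dim Y_x$, with equality only if $z(x') = z(x)$. Hence
\[ X_i = \{ x \in X \mid \dim Y_x \geqslant i \} \]
is closed, and $z$ is locally constant on $X_i \setminus X_{i+1}$.

We construct open sets $U_e, U_{e-1}, \ldots, U_0$ such that $X_i \subset U_i \cup \ldots \cup U_e$ and each $U_i$ is a finite disjoint union of small open sets. Suppose $U_e, \ldots, U_{i+1}$ have been chosen. The set $X_i \setminus (U_{i+1} \cup \ldots \cup U_e)$ is compact and lies in $X_i \setminus X_{i+1}$. The fibers of $z$ therefore divide it into finitely many compact small pieces. These pieces have pairwise disjoint open neighborhoods. From each neighborhood remove those of the closed sets $\rho_j^{-1}(0)$, $\rho_j^{-1}(1)$ which the piece does not meet. The resulting neighborhoods are small, and we let $U_i$ be their union.

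The small sets used for $i = 0, \ldots, e$ cover $X_0 = X$. A point lies in at most one of them for each $i$.
\end{proof}

\section{A cube of valuations} \label{sect.cube}

This section is devoted to the following estimate.

\begin{prop} \label{prop.main}
Assume $\Char(k) = p > 0$. Let $\cC$ be a closure operator such that $e_k^{\cC}(\mu) > 0$ for some $\mu \geqslant 5$. Then for every $n \geqslant 5$,
\[ e_k^{\cC}(n) > \frac{n - (p+1)\mu}{p} . \]
\end{prop}

We may assume that $n \geqslant (p+1)\mu$. Put
\[ s = \left\lfloor \frac{n - \mu + 2}{p} \right\rfloor - \mu + 1 . \]
Then $s > (n - (p+1)\mu)/p \geqslant 0$. We will show that $e_k^{\cC}(n) \geqslant s$.

Let $\pi$ be a new variable, fixed by $G = \Alt_n$. Set $L = L_n(\pi)$, $K = K_n(\pi)$ and $\Omega = \cC(K)$. Among $x_1, \ldots, x_n$ choose $s + \mu - 1$ disjoint blocks of $p$ variables, and rename the variables of the $i$th block as $x_{i,t}$, $t \in \mathbb{Z}/p\mathbb{Z}$. The set $R_0$ of remaining variables has at least $\mu - 2$ elements.

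Let $c_i \in \Sym_n$ be the $p$-cycle $x_{i,t} \mapsto x_{i,t+1}$, and put $y_{i,l} = (c_i - 1)^l x_{i,0}$. Then $y_{i,0}, \ldots, y_{i,p-1}$ is a basis of the linear span of the $i$th block. Moreover,
\begin{equation} \label{e.unipotent}
c_i(y_{i,l}) = y_{i,l} + y_{i,l+1} \qquad \text{and} \qquad y_{i,p} = 0 ,
\end{equation}
the second equality because $\Char(k) = p$.

Given $\lambda = (\lambda_1, \ldots, \lambda_s) \in Q$, put $\lambda_i = 1$ for $s < i \leqslant s + \mu - 1$. Let $v_\lambda$ be the monomial valuation on $L$, trivial on $k$, with weights
\[ v_\lambda(\pi) = 1, \qquad v_\lambda(y_{i,l}) = l \lambda_i \quad (0 \leqslant l < p), \qquad v_\lambda(x) = 0 \quad (x \in R_0). \]
Its residue field is purely transcendental over $k$, on the residues of any basis of the group of Laurent monomials of weight $0$. For $j = 1, \ldots, s$ define
\[ g_j = c_{s+1} c_j^{-1} \in G \qquad \text{and} \qquad R_j = R_0 \cup \{ x_{j,t} \mid t \in \mathbb{Z}/p\mathbb{Z} \} . \]
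Note that $|R_j| \geqslant \mu$. We write $\Alt(R_j) \subset G$ for the alternating group of $R_j$.

\begin{lem} \label{lem.faces}
Let $w$ be any extension of $v_\lambda$ to $\ol{K}$, and keep the notation of Section~\ref{sect.ram}. Let $1 \leqslant j \leqslant s$.

\smallskip
(a) If $\lambda_j = 1$, then $g_j \in I'$.

\smallskip
(b) If $\lambda_j = 0$, then $\Alt(R_j) \subset D'$.
\end{lem}

\begin{proof}
(a) Let $B = \{ j, s+1, \ldots, s+\mu-1 \}$, so that $\lambda_i = 1$ for $i \in B$. Let $H \simeq \Alt_\mu$ permute the blocks indexed by $B$, by the rule $\sigma(x_{i,t}) = x_{\sigma(i),t}$. Then $H \subset D$.

The monomials $y_{i,l}/\pi^l$ with $i \in B$, together with suitable monomials in the other variables, form a basis of the monomials of weight $0$. The group $H$ permutes this basis, and acts naturally on the $y_{i,0}$ with $i \in B$. By Lemma~\ref{lem.noname} and Proposition~\ref{prop.ram}(a), $[H, I] \subset I'$.

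By~\eqref{e.unipotent}, for $i \in B$ the cycle $c_i$ changes each variable by a term of strictly larger weight. So $c_i$ preserves $v_\lambda$ and acts trivially on the residue field. In particular, $u = c_j c_{s+2}^{-1}$ lies in $I$. Choose $\sigma \in H$ which takes $j$ to $s+1$ and fixes $s+2$. Then $g_j = \sigma u \sigma^{-1} u^{-1} \in I'$.

\smallskip
(b) Here all $y_{j,l}$ have weight $0$, so we may use the variables $x_{j,t}$ in their place in the definition of $v_\lambda$. Hence $\Alt(R_j) \subset D$. Let $H$ be the alternating group of a $\mu$-element subset of $R_j$. Lemma~\ref{lem.noname} and Proposition~\ref{prop.ram}(a) give $H \subset D'$. Since $D'$ is normal in $D$ and $\Alt(R_j)$ is simple, $\Alt(R_j) \subset D'$.
\end{proof}

In particular, the normal subgroup $\Gal(L\Omega/\Omega)$ of $G$ is non-trivial, and so equals $G$.

If $w$ is a valuation on a field $E$ and $f \in E$, we write $f(w) \in \bbP^1(Ew)$ for the residue of $f$. Here $f(w) = \infty$ if $w(f) < 0$.

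\begin{lem} \label{lem.model}
Let a finite group $G$ act faithfully on a field $E$. There is a finite $G$-stable set $\Phi \subset E$ such that, for every valuation $w$ on $E$, the subgroup
\[ J(w) = \{ g \in G \mid (gf)(w) = f(w) \text{ for all } f \in \Phi \} \]
is solvable. This subgroup contains the inertia group of $w$ and is normalized by its decomposition group.
\end{lem}

\begin{proof}
The valuation rings of $E$ form a closed, hence compact, subset $V$ of $\{0,1\}^E$. For $f, f' \in E$, the condition $f(w) = f'(w)$ depends on whether finitely many given elements lie in the valuation ring. It therefore defines a closed subset of $V$.

Let $H \subset G$ be a non-solvable subgroup. For $f \in E$ let $V_f \subset V$ be the closed set on which $(hf)(w) = f(w)$ for all $h \in H$. A valuation lying in every $V_f$ would have $H$ in its inertia group, contrary to (V3). So finitely many of the $V_f$ already have empty intersection. Let $\Phi$ be the union of the $G$-orbits of the elements $f$ obtained in this way for all $H$. Then $J(w)$ is always solvable.

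Clearly $J(w)$ contains the inertia group. Suppose $g \in J(w)$ and $\delta$ lies in the decomposition group, inducing $\ol{\delta}$ on $Ew$. For $f \in \Phi$,
\[ (\delta g \delta^{-1} f)(w) = \ol{\delta}\big((g\delta^{-1}f)(w)\big) = \ol{\delta}\big((\delta^{-1}f)(w)\big) = f(w). \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.main}]
Put $e = e_k^{\cC}(n)$. Since $\cC(K_n) \subset \Omega$, there is a field $k \subset F \subset \Omega$ with $\trdeg_k(F) = e$ and $L \subset \Omega\ol{F}$. Restriction identifies $\Gal(\Omega\ol{F}/\Omega)$ with $\Gal(\ol{F}/\Omega \cap \ol{F})$. Hence $G = \Gal(L\Omega/\Omega)$ acts faithfully on $E = L\Omega \cap \ol{F}$. Choose $\Phi \subset E$ as in Lemma~\ref{lem.model}. Let $Z \subset (\bbP^1_k)^{\Phi}$ be the closure of the $E$-valued point $(f)_{f \in \Phi}$. Then $\dim(Z) \leqslant e$.

\smallskip
{\bf The space $X$.} Let $L_1 \subset \ol{K}$ be a finite normal extension of $L$ containing $\Phi$, and put $\Delta = \Aut(L_1/L)$. Let $X$ be the set of valuations $w \colon L_1^* \to \mathbb{R}$ which extend some $v_\lambda$, with the topology of pointwise convergence. Define $\rho(w) = \lambda$. This map is continuous, since $\rho_j(w) = w(y_{j,1})$.

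For $f \in L^*$, the function $\lambda \mapsto v_\lambda(f)$ is continuous on $Q$, and hence bounded. For $f \in L_1^*$, the minimal polynomials of $f$ and $f^{-1}$ over $L$ then show that $w(f)$ is bounded on $X$. Thus $X$ is a closed subset of a product of compact intervals, and is compact Hausdorff. The map $\rho$ is surjective, and by (V3) its fibers are the $\Delta$-orbits. So $\rho$ identifies $X/\Delta$ with $Q$.

\smallskip
{\bf The center map.} For $w \in X$, let $z(w) \in Z$ be the scheme point underlying $(f(w))_{f \in \Phi}$. Let $T$ be a multihomogeneous polynomial over $k$ of multidegree $(n_f)_{f \in \Phi}$. Let $T_0 \in L_1$ be its value at the homogeneous coordinates $(1, f)_{f \in \Phi}$. Then $T$ vanishes at $z(w)$ if and only if $T_0 = 0$ or
\[ w(T_0) > \sum_{f \in \Phi} n_f \min\{0, w(f)\} . \]
This is an open condition on $w$. A closed subset of $Z$ is defined by finitely many such $T$, so it has open preimage under $z$.

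\smallskip
{\bf The fibers of $z$ are small.} The condition $g \in J(w)$ says that certain pairs of coordinates agree at $z(w)$. So $J(w)$ depends only on $z(w)$. It thus suffices to show that $g_j \in J(w)$ if $\rho_j(w) = 1$, and $g_j \notin J(w)$ if $\rho_j(w) = 0$. Extend $w$ to $\ol{K}$. By Lemma~\ref{lem.model}, $J(w)$ contains $I'$ and is normalized by $D'$.

If $\rho_j(w) = 1$, then $g_j \in I' \subset J(w)$ by Lemma~\ref{lem.faces}(a).

Suppose $\rho_j(w) = 0$ and $g_j \in J(w)$. By Lemma~\ref{lem.faces}(b), $\Alt(R_j)$ normalizes $J(w)$. The cycle $c_{s+1}$ is disjoint from $R_j$, while $c_j$ is a non-trivial permutation of $R_j$. Choose $\sigma \in \Alt(R_j)$ which does not commute with $c_j$. Then
\[ 1 \neq [\sigma, c_j^{-1}] = [\sigma, g_j] \in J(w) \cap \Alt(R_j) . \]
So $J(w) \cap \Alt(R_j)$ is a non-trivial normal subgroup of $\Alt(R_j)$. It is also solvable, by our choice of $\Phi$. This is impossible, as $|R_j| \geqslant 5$.

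\smallskip
By Lemma~\ref{lem.center}, $X$ has a finite cover of order $\leqslant e+1$ by small open sets. By Lemma~\ref{lem.lebesgue}, $e + 1 \geqslant s + 1$.
\end{proof}

\section{Proofs of Theorems~\ref{thm.main1} and~\ref{thm.main2}} \label{sect.proof12}

\begin{proof}[Proof of Theorem~\ref{thm.main1}]
We may assume that $d_1 = \ldots = d_r = d$. Let $\cC_i(K) = K^{[m; \, d, \ldots, d]}$, with $i$ copies of $d$. Put
\[ \mu_i = (p+1)^i (m+d) - d, \]
so that $\mu_0 = m$ and $\mu_i = (p+1)\mu_{i-1} + pd$. We claim that $e_k^{\cC_i}(n) > 0$ whenever $n \geqslant \mu_i$.

If $\Char(k) = 0$, extend the $2$-adic valuation of $\bbQ$ to $k$. Corollary~\ref{cor.char0} then reduces the claim to characteristic $2$. So assume that $\Char(k) = p$, and argue by induction on $i$. The case $i = 0$ holds because $\Alt_n \notin \cS_m$ for $n \geqslant m$. Let $i \geqslant 1$ and $n \geqslant \mu_i$. The induction hypothesis and Proposition~\ref{prop.main} give
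\[ e_k^{\cC_{i-1}}(n) > \frac{\mu_i - (p+1)\mu_{i-1}}{p} = d . \]
By Lemma~\ref{lem.next}, $e_k^{\cC_i}(n) > 0$. This proves the claim.

If $f_n$ has a root in $\cC_r(k(a_1, \ldots, a_n))$, then it splits there by normality. Hence $L_n \subset \cC_r(K_n)$, and the claim shows that $n < \mu_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main2}]
Let $\cC(K) = K^{(d)}$. By \cite[Proposition 8.1(b)]{rei}, $\rd_k(G) \leqslant d$ if and only if $G$ has no non-trivial torsors over fields closed at level $d$. Suppose (a) fails. Then some field closed at level $d$ is not algebraically closed. Being perfect, it has a non-trivial finite separable extension. Thus $\rd_k(\Sym_\mu) > d$ for some $\mu$.

Fix any such $\mu$. There exist a field $K = \cC(K)$ and a monic polynomial $f \in K[x]$ of degree $\mu$ which does not split over $K$. By (C1), $\mu \geqslant 5$. Choose a valuation $w$ on the algebraic closure of $K(a_1, \ldots, a_\mu)$ such that $w$ is trivial on $K$, the residue field of $K(a_1, \ldots, a_\mu)$ is $K$, and $f_\mu$ reduces to $f$. If $f_\mu$ split over $\cC(k(a_1, \ldots, a_\mu))$, then by (C2) and (C3) the polynomial $f$ would split over $K$. Since $\cC(K_\mu) = \cC(k(a_1, \ldots, a_\mu))$, we conclude that $e_k^{\cC}(\mu) > 0$.

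The inequality in (b) is trivial for $n < 5$. For $n \geqslant 5$, if the splitting field of $f_n$ over $\cC(K_n)$ descends to a subfield $F$, then $L_n \subset \cC(K_n)\ol{F}$. So $\ed_k^{(d)}(n) \geqslant e_k^{\cC}(n)$, and the inequality follows from Proposition~\ref{prop.main}.

Finally, let $k_0$ be algebraically closed of characteristic $0$, and extend the $p$-adic valuation to a valuation $w$ on $k_0$. The number $\rd_k(\Sym_\mu)$ depends only on $\Char(k)$; see \cite[Theorem 1.2]{rei}. The above argument therefore applies over $k_0 w$. Corollary~\ref{cor.char0} transfers the inequality to $k_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main3}} \label{sect.proof3}

The group $G_n = \SL_n(\bbF_q)$ is quasi-simple for $n \geqslant 2$ and $q \geqslant 4$. The quotient $G_n/Z(G_n)$ acts faithfully on $k(x_1/x_n, \ldots, x_{n-1}/x_n)$. Hence $L^{Z(G_n)} \subset K^{+(n-1)}$. Since $Z(G_n)$ is cyclic, $L \subset K^{[5; \, n-1]}$.

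We turn to the lower bound. For a closure operator $\cC$, write $b^{\cC}(n) = e^{\cC}(L/K)$. We claim that for $n \geqslant 3$,
\begin{equation} \label{e.step}
b^{\cC}(n-1) > 0 \quad \Longrightarrow \quad b^{\cC}(n) \geqslant b^{\cC}(n-1) + 1 .
\end{equation}
Indeed, let $w$ extend the $x_n$-adic valuation of $L$. Let $H = G_{n-1}$ act on $x_1, \ldots, x_{n-1}$ and fix $x_n$. Then $H \subset D$, and $H$ acts in the standard way on $Lw = k(x_1, \ldots, x_{n-1})$. The inertia group contains the transvections $x_i \mapsto x_i + \alpha_i x_n$, where $\alpha_i \in \bbF_q$ and $i < n$. The group $H$ acts non-trivially on these by conjugation. So $[H, I]$ contains a non-trivial transvection, and~\eqref{e.step} follows from Proposition~\ref{prop.ram}(c).

Let $\cC_i(K) = K^{[5; \, d_1, \ldots, d_i]}$ and $t_i = d_1 + \ldots + d_i$. We show by induction on $i$ that
\begin{equation} \label{e.sl}
b^{\cC_i}(n) \geqslant n - 1 - t_i \qquad \text{for all } n \geqslant 2 .
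\end{equation}
By~\eqref{e.step}, it is enough to check that $b^{\cC_i}(t_i + 2) > 0$. For $i = 0$ this holds because $G_2$ is not solvable. For $i \geqslant 1$, the induction hypothesis gives $b^{\cC_{i-1}}(t_i + 2) \geqslant d_i + 1$, and Lemma~\ref{lem.next} applies.

If $L \subset \cC_r(K)$, then $b^{\cC_r}(n) = 0$, and~\eqref{e.sl} gives $t_r \geqslant n-1$. \qed

\section{Can the bound on the depth be removed?} \label{sect.limits}

For bounded depth, the linear growth in Theorem~\ref{thm.main1} cannot be improved, since one function of $n$ variables solves $f_n$. However, the theorem says nothing once $r \geqslant \log_{p+1}(n)$. Proposition~\ref{prop.main} shows that a large polynomial survives one more layer than a smaller one. To prove that $\rd_k(\Sym_n) > d$, one needs a single polynomial which survives all layers.

Non-trivial valuations over $k$ cannot supply such a polynomial in the first open case. Suppose $\Omega$ is closed at level $d$ and $\trdeg_k(\Omega) = d+1$. Let $w$ be a non-trivial valuation on $\Omega$ which is trivial on $k$. By (V2), a transcendence basis of $\Omega w$ lifts to at most $d$ elements of $\Omega$. The algebraic closure of the field they generate over $k$ lies in $\Omega$. So $\Omega w$ is algebraically closed, and all decomposition groups of $w$ over $\Omega$ are prosolvable. Hence the hypothesis of Proposition~\ref{prop.ram} is never satisfied for such $w$. On the other hand, by Theorem~\ref{thm.main2}, one example with $\rd_k(G) > d$ in positive characteristic, found by any method, would give a linear lower bound on $\ed^{(d)}(n)$ both in that characteristic and over the complex numbers.

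\end{document}
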